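\documentclass[10pt, letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\tTh}{\widetilde\Theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\newcommand{\problembox}[2]{\begin{center}\fbox{\begin{minipage}{0.94\linewidth}\textbf{#1}\par\smallskip #2\end{minipage}}\end{center}}

\title{Nearly Linear Time Laplacian Solvers Need Nearly Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

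\begin{document}
\maketitle

\begin{abstract}
We study the time needed to approximately solve a Laplacian system $Lx=b$ when the graph, which has $n$ vertices and $m$ edges, is read-only and the solver has $S$ bits of workspace. These systems can be solved in nearly linear time [Spielman--Teng, STOC 2004], and they can be solved in logarithmic space [Doron--Le Gall--Ta-Shma, RANDOM 2017]. We show that no solver comes close to doing both. Our lower bounds are unconditional, and they let the solver emit the entries of $x$ in any order it likes. For accuracy $1/\log n$ in the usual energy norm, our results are as follows.
\begin{itemize}[itemsep=3pt]
\item On weighted graphs, every randomized solver needs time $\tOm(mn/S)$. Hence the optimal time--space product of Laplacian solving is $\tTh(mn)$ at every density.
\item On simple unweighted graphs with $m\le n^2/S$, time $\tOm(m\sqrt{n/S})$ is necessary. A polynomial slowdown is also enough: we give a solver with space $\tO(S)$ and time $\tO(m(n/S)^6)$.
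\item Every quantum solver for weighted graphs needs time $\tOm(n\sqrt{m/S})$. So the $\tO(\sqrt{mn})$ running time of Apers and de Wolf requires $\tOm(n)$ memory as well.
\item One entry can be much cheaper than the whole vector. We approximate an effective resistance in a simple unweighted graph in time $\tO(n^2)$ with $O(\log n)$ bits, where simulating the random walk takes time $\Theta(n^3)$. On dense graphs, this is nearly linear time and logarithmic space at once.
\end{itemize}
For a small constant accuracy $\eps$, the lower bounds lose only $O(\eps^2)$ in the exponent of $n/S$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Solving a linear system $Lx=b$ in the Laplacian $L$ of an undirected graph is a central task in algorithm design and in complexity theory alike. In algorithm design, its role goes back to Spielman and Teng~\cite{ST14}, who showed that on a graph with $n$ vertices and $m$ edges an approximate solution can be found in time $\tO(m)$.\footnote{The notations $\tO$, $\tOm$, and $\tTh$ hide powers of $\log n$, and logarithms are to base $2$. We have not tried to optimize these factors or any of our constants.} Their solver became a standard subroutine, for instance in graph sparsification~\cite{SS11} and maximum flow~\cite{CKMST11}. The fast solvers are iterative and keep several vectors of length $n$ in memory. They need little more than that: Kelner and Levin~\cite{KL13} sparsify the graph in one pass, after which $\tO(n)$ bits suffice.

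In complexity theory, Laplacian systems are the natural next problem after undirected connectivity, which Reingold~\cite{Rei08} placed in logarithmic space. Doron, Le Gall, and Ta-Shma~\cite{DLT17} solve them in randomized logarithmic space, and Murtagh, Reingold, Sidford, and Vadhan~\cite{MRSV17} solve them deterministically in nearly logarithmic space. Here the graph is read-only and the solution goes to a write-only tape. These algorithms never hold a vector. They recompute each number whenever it is needed, and their running times are far from linear.

The two lines of work share techniques, but no solver has the strengths of both. As far as we know, nothing ruled such a solver out. The classical time--space lower bounds for linear algebra~\cite{Abr91,BKW24} concern exact solutions of general systems, whereas a Laplacian solver faces a very special matrix and may get every entry slightly wrong. We therefore ask:
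\begin{center}
\begin{minipage}{0.86\linewidth}
\centering
\emph{Can a Laplacian system be approximately solved in nearly linear time\\ with $S\ll n$ bits of workspace?}
\end{minipage}
\end{center}
We answer this question in the negative. Our main findings are the following.
\begin{itemize}
\item \emph{The known fast solvers have optimal time--space product.} Every solver for weighted graphs satisfies $TS=\tOm(mn)$, where $T$ is its running time. Sparsifying and then solving attains this bound. An analogous lower bound holds for quantum solvers.
\item \emph{Weights are not the cause.} On sparse unweighted graphs, reducing the space by a factor $k$ below $n$ raises the optimal running time by a factor between $k^{1/2}$ and $k^6$, up to logarithms. In particular, time $n^{1+o(1)}$ is possible if and only if the space is at least $n^{1-o(1)}$.
\item \emph{Single entries behave differently.} On dense unweighted graphs and with polylogarithmic space, the vector of electrical potentials takes time $\tOm(n^{5/2})$, while one effective resistance takes time $\tO(n^2)$.
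\end{itemize}

\subsection{The Read-Only Model}\label{sec:model}

The input is a connected graph $G=([n],E,w)$ with positive integer weights and an integer vector $b$ whose entries sum to zero. All input numbers are polynomially bounded. An algorithm reads the input through \emph{probes}, each of which returns an entry of $b$, the degree of a vertex, or the $j$th neighbor of a vertex together with the weight of that edge. Our lower bounds also permit probes for the weight of a given pair of vertices and for the position of an edge in the list of its other endpoint.

The algorithm writes one pair $(v,\tilde x(v))$ for each vertex $v$ to a write-only stream. It is an \emph{$\eps$-solver} if, on every input, with probability at least $2/3$,
\[
  \|\tilde x-L^+b\|_L\le\eps\,\|L^+b\|_L,\qquad\text{where } \|f\|_L\coloneqq\sqrt{f^\top Lf}
\]
and $L^+$ is the pseudoinverse. This is the guarantee of~\cite{ST14}. The \emph{space} of the algorithm is its number of bits of read--write memory. For quantum algorithms, we count bits and qubits together, and the output is classical.

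\paragraph{Modeling choices.}
The order of the output pairs may depend on the input and on the random choices. A solver can thus emit the entries along a traversal of the graph, and our bounds do not stem from forcing it to sort. We do require that each entry is written once. An output array to which the solver could add increments would be a form of working memory of size $n$.

\subsection{Our Results}\label{sec:results}

Our main result is the following tradeoff. The hard instances have $b=e_s-e_t$, so they ask for the potentials of a unit current between two vertices.

\begin{maintheorem}[Classical lower bounds]\label{thm:classical}
Let $0<\eps\le2^{-27}$ and $\delta\coloneqq2^{37}\eps^2<10^{-5}$. Let $n\le m\le n^2$ and $\log n\le S\le n$ be integers. Consider randomized $\eps$-solvers with space $S$ for graphs with at most $n$ vertices and at most $m$ edges.
\begin{enumerate}[label=(\alph*),nosep,topsep=3pt]
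\item Every such solver for weights in $\{1,\dots,n^5\}$ makes $\tOm(m(n/S)^{1-\delta})$ probes in the worst case.
\item If $m\le n^2/S$, every such solver for simple unweighted graphs makes $\tOm(m(n/S)^{1/2-\delta})$ probes in the worst case.
\end{enumerate}
\end{maintheorem}

Thus nearly linear time requires space $\tOm(n)$ already for a fixed constant $\eps$. For $\eps=O(1/\sqrt{\log n})$ we have $n^\delta=O(1)$, and $\delta$ disappears from the bounds. Part~(a) is then matched by sparsifying the graph in one pass and solving the sparsified system in memory (Fact~\ref{fact:tools}).

\begin{maincorollary}\label{cor:product}
For $\eps=1/\log n$, the smallest product of time and space of an $\eps$-solver for weighted graphs is $\tTh(mn)$.
\end{maincorollary}

\paragraph{Quantum solvers.}
Apers and de Wolf~\cite{AdW22} gave a quantum $\eps$-solver that runs in time $\tO(\sqrt{mn}/\eps)$. It has only $O(\log n)$ qubits, but it also uses $\tO(\sqrt{mn}/\eps)$ bits of quantum-accessible classical memory. We show that $\tOm(n)$ of this memory is unavoidable.

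\begin{maintheorem}[Quantum lower bound]\label{thm:quantum}
In the setting of Theorem~\ref{thm:classical}(a), every quantum $\eps$-solver with space $S$ makes $\tOm(\sqrt{mn}\,(n/S)^{1/2-\delta})$ probes.
\end{maintheorem}

\paragraph{Upper bounds.}
Theorem~\ref{thm:classical}(b) has the right form, up to the value of the exponent.

\begin{maintheorem}[A solver with sublinear space]\label{thm:solver}
For $1\le S\le n$ and $1/n\le\eps\le1/2$, there is a randomized $\eps$-solver for simple unweighted graphs with space $\tO(S/\eps^2)$ and time $\tO(m(n/S)^6/\eps^2)$.
\end{maintheorem}

Our last result concerns the effective resistance $R(s,t)=(e_s-e_t)^\top L^+(e_s-e_t)$. The known estimators with logarithmic space simulate the simple random walk~\cite{PLYG21,AP22}, which takes $\Theta(n^3)$ steps on a clique with a long path attached.

\begin{maintheorem}[One resistance in logarithmic space]\label{thm:resistance}
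Let $0<\eps\le1/2$. There is a randomized algorithm that, given a connected simple unweighted graph and vertices $s\ne t$, approximates $R(s,t)$ within a factor $1\pm\eps$ with probability at least $2/3$. It uses space $O(\log(n/\eps))$ and time $O(n^2\eps^{-3}\log^2(n/\eps))$.
\end{maintheorem}

Three resistances determine the potential difference $x(v)-x(t)$ of the solution $x=L^+(e_s-e_t)$, so this also yields single entries (Remark~\ref{rem:entry}).

\begin{table}[t]
\centering\small
\caption{Time bounds with space $S$ and accuracy $1/\log n$, ignoring polylogarithmic factors.}
\label{tab:results}
\medskip
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Output} & \textbf{Setting} & \textbf{Lower bound} & \textbf{Upper bound}\\
\midrule
Vector & weighted & $mn/S$ (Thm.~\ref{thm:classical}) & $m$ for $S=n$ \cite{ST14,KL13}\\
Vector & unweighted & $m\sqrt{n/S}$ if $m\le n^2/S$ (Thm.~\ref{thm:classical}) & $m(n/S)^6$ (Thm.~\ref{thm:solver})\\
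Vector & weighted, quantum & $n\sqrt{m/S}$ (Thm.~\ref{thm:quantum}) & $\sqrt{mn}$ for $S=\sqrt{mn}$ \cite{AdW22}\\
One resistance & unweighted & --- & $n^2$ for $S=\log n$ (Thm.~\ref{thm:resistance})\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Scope.}
Table~\ref{tab:results} summarizes the bounds. We determine the optimal time--space product, but not the whole tradeoff curve: we give no solver with time $\tO(mn/S)$ for small $S$, and the exponent for unweighted graphs remains between $1/2$ and $6$. Our lower bounds rely on the solver having many outputs and say nothing about a single entry. Appendix~\ref{sec:related} discusses earlier work and the origin of the techniques we use.

\subsection{Technical Overview}\label{sec:overview}

\subsubsection*{Lower Bounds}

\paragraph{Overview of Theorem~\ref{thm:classical}.}
We use the method of Borodin and Cook~\cite{BC82}. We cut the computation into blocks and show that a block, which inherits only $S$ bits from the past, produces only $O(S)$ accurate outputs. To obtain $TS\approx mn$, this must hold for blocks that read almost as much as the whole graph.

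We divide the edges among $B=\tO(S)$ \emph{boxes}. Box $j$ is attached to $s$ or to $t$, according to a random bit $z_j$, at a random one of about $m/B$ possible places. Its potential is then about $z_j$, after normalization, and learning $z_j$ takes about $m/B$ probes. This alone is not hard enough. A solver can find one bit, print the potentials of that box, forget the bit, and move on, in linear time overall.

We therefore add $N\gg B$ \emph{centers} and join each of them by \emph{wires} of low conductance to $r$ boxes, chosen according to an expander. The potential of a center is close to the average of its $r$ bits. In any set of $\Theta(S)$ centers, most have many boxes that they share with no other center of the set. So whichever centers a block decides to print, their potentials depend on more hidden bits than it can remember or find. This gives $\Omega(N/S)$ blocks of $\tOm(m)$ probes each.

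\emph{The role of the accuracy.} An average of $r$ fair bits is within about $1/\sqrt r$ of $1/2$, so the solver is forced to look at the bits only if $r\lesssim1/\eps^2$. On the other hand, expansion requires $B\approx S(N/S)^{O(1/r)}$. These two constraints produce the loss $\delta=O(\eps^2)$.

\emph{Removing the weights.} About $N/S$ wires end at each box, and together they must conduct less than the hidden attachment. In a weighted graph a wire is one light edge, and we can take $N\approx n$. In an unweighted graph it is a path of length about $N/S$. The wires then have $N^2/S$ vertices, and we take $N\approx\sqrt{nS}$.

\paragraph{Overview of Theorem~\ref{thm:quantum}.}
The instance is the same, and a quantum block has a budget of about $\sqrt{m/B}$ probes for each of $S$ boxes. We first show, by recording queries~\cite{Zha19,HM23}, that its final amplitudes are exponentially close to polynomials of low degree in $z$. Any fixed output is accurate for only an exponentially small fraction of the vectors $z$, and by hypercontractivity a polynomial of low degree cannot concentrate on so small a set. This applies to each output separately, so the block may choose its centers adaptively.

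\subsubsection*{Upper Bounds}

\paragraph{Overview of Theorem~\ref{thm:solver}.}
We sample $S$ landmarks, use random walks to build the system that $Lx=b$ induces on them, and solve it in memory. Further walks extend the solution to the other vertices, one vertex at a time. A martingale argument bounds the energy of the sampling noise by the energy of the solution times the length of a walk.

\paragraph{Overview of Theorem~\ref{thm:resistance}.}
The simple random walk is slow because it lingers among vertices of high degree. The Metropolis walk~\cite{NOSY10,Kos13} avoids this by giving the edge $uv$ resistance $\max\{d(u),d(v)\}$, but this changes the quantity we want. We use the resistance $\lambda+\max\{d(u),d(v)\}$ and prove that the effective resistance becomes $\lambda R(s,t)+O(n)$. The reason is that a vertex of degree $d$ has $d$ neighbors of almost the same potential, so such vertices cover only a short range of potentials. For $\lambda R(s,t)\approx n/\eps$, the error is negligible and the walk is still fast.

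\section{Preliminaries}\label{sec:prelims}

\subsection*{Model Definitions}

For the lower bounds, an algorithm with space $S$ and $T$ probes has a state of $S$ bits, or $S$ qubits in the quantum case. It alternates $T$ probes with arbitrary operations that do not depend on the input. These operations may depend on the step number, use randomness or measurements, and emit classical outputs. A quantum probe is the unitary that XORs the answer into a register. This model includes branching programs of width $2^S$ and length $T$.

For the upper bounds, we use a word RAM that can draw a uniform integer from a given range in one step. Real numbers are kept to polylogarithmically many bits.

\subsection*{Notation and Conventions}

\paragraph{Energy and resistance.}
We write $d(v)$ for the degree of $v$, and $\En_G(f)\coloneqq\sum_{uv\in E}w_{uv}(f(u)-f(v))^2=\|f\|_L^2$ for the \emph{energy} of $f$. An edge of weight $w$ has conductance $w$ and resistance $1/w$. The random walk on a weighted graph, in which we allow loops, follows an incident edge with probability proportional to its weight.

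\begin{fact}[see {\cite[Chapters~9 and~10]{LP17}}]\label{fact:resistance}
Let $s\ne t$ be vertices of a connected weighted graph, and let $w(v)$ be the total weight at $v$.
\begin{enumerate}[label=(\alph*),nosep,topsep=3pt]
\item Every $f$ satisfies $(f(s)-f(t))^2\le R(s,t)\,\En(f)$, with equality for $f=L^+(e_s-e_t)$.
\item $R(s,t)$ is the minimum of $\sum_e\theta_e^2/w_e$ over unit flows $\theta$ from $s$ to $t$. It is a metric, and in an unweighted graph it lies between $1/d(s)$ and the distance of $s$ and $t$.
\item For the walk from $s$, the number of time steps spent at $s$ before hitting $t$ is geometric with mean $w(s)R(s,t)$. The expected time to hit $t$ is at most $R(s,t)\sum_vw(v)$.
\end{enumerate}
\end{fact}

\paragraph{Schur complements.}
Let $G$ be unweighted, let $A\ne\emptyset$ be a set of vertices, and let $(X_i)$ be the random walk. Put $\tau\coloneqq\min\{i\ge0:X_i\in A\}$ and $\tau^+\coloneqq\min\{i\ge1:X_i\in A\}$. The \emph{harmonic extension} of $y\in\mathbb R^A$ is $(Hy)(v)\coloneqq\Ex_v[y(X_\tau)]$, and the \emph{Schur complement} is $M\coloneqq H^\top LH$.

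\begin{fact}[standard; see, e.g., \cite{DGGP19}]\label{fact:schur}
The vector $Hy$ has minimum energy among the extensions of $y$. The matrix $M$ is the Laplacian on $A$ with the symmetric weights $d(a)\Pr_a[X_{\tau^+}=a']$. If $Lx=b$, then $M(x|_A)=H^\top b$. If $c$ is supported on $A$ and sums to zero, then $c^\top M^+c=c^\top L^+c$.
\end{fact}

\paragraph{Additional tools.}

\begin{fact}\label{fact:tools}
The following hold.
\begin{enumerate}[label=(\alph*),nosep,topsep=3pt]
\item \emph{(Bonami's lemma, see \cite[Section~9.1]{OD14}.)} If $f:\{0,1\}^B\to\mathbb R$ has degree at most $h$, then $\Ex[f^4]\le9^h\,\Ex[f^2]^2$ under the uniform distribution.
\item \emph{(Barnes and Feige~\cite{BF96}.)} On a connected simple graph with at least $k$ vertices, the random walk visits $k$ distinct vertices within $O(k^3)$ steps in expectation.
\item \emph{(Matrix Chernoff bound~\cite{Tro12}.)} Let $Z$ be a sum of independent positive semidefinite matrices of dimension at most $n$, each of which is always $\preceq\rho\,\Ex Z$. For $0<\eps<1$, we have $(1-\eps)\Ex Z\preceq Z\preceq(1+\eps)\Ex Z$ except with probability $2n\exp(-\eps^2/(3\rho))$.
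\item \emph{(Sparsifying and solving~\cite{SS11,KL13,ST14}.)} From a stream of polynomially many weighted edges on $k\le n$ vertices, one can compute, with high probability, a Laplacian within a factor $1\pm\eps$ of theirs in the semidefinite order. This takes space $\tO(k/\eps^2)$ and amortized time $\tO(1)$ per edge. A system in the resulting Laplacian can be solved to accuracy $\eps$ in time and space $\tO(k/\eps^2)$.
\end{enumerate}
\end{fact}

\section{Lower Bounds for Laplacian Solvers}\label{sec:lower}

In this section, we prove Theorems~\ref{thm:classical} and~\ref{thm:quantum}. Both follow from a lower bound for the problem below. Section~\ref{sec:reduction} embeds this problem into a Laplacian system, Section~\ref{sec:block} bounds what one block can achieve, and Section~\ref{sec:final} combines the blocks.

\problembox{Hidden Averages}{
\textbf{Instance.} There are $B$ \emph{boxes}. Box $j$ has a position $p_j\in[U]$ and a bit $z_j\in\{0,1\}$, all uniform and independent. There are $N$ \emph{items}. Item $i$ has a fixed public set $\Gamma(i)$ of $r$ boxes, and its \emph{value} is $y_i\coloneqq\frac1r\sum_{j\in\Gamma(i)}z_j$.

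\smallskip
\textbf{Queries.} The query $P(j,p)$ returns $z_j$ if $p=p_j$, in which case box $j$ is \emph{opened}. Otherwise it returns $\bot$.

\smallskip
\textbf{Output.} A \emph{guess} is a set $Y$ of $K$ items together with real numbers $(\hat y_i)_{i\in Y}$. It is \emph{good} for $z$ if $|\hat y_i-y_i|\le\eta$ for at least $K/2$ items $i\in Y$.}

\paragraph{Parameters.}
We assume that $n$ is large. We may also assume $\eps\ge2^{-27}/\sqrt{\log n}$, since a more accurate solver is also a solver for this value of $\eps$, at which $n^\delta=O(1)$. Until the end of Section~\ref{sec:final}, let $S\le n/\log^5n$. We set
\[
 r\coloneqq\lfloor2^{-31}\eps^{-2}\rfloor,\qquad \eta\coloneqq2^{-10}/\sqrt r,\qquad h\coloneqq8S,\qquad K\coloneqq8h .
\]
Then $2^{23}\le r=O(\log n)$ and $32/r\le\delta$. The number of items is $N\coloneqq\lfloor n/(8r)\rfloor$ for weighted graphs and $N\coloneqq\lfloor\sqrt{nS}/\log^2n\rfloor$ for unweighted graphs. In both cases, $4K\le N\le n$. Finally, we set
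\[
 D\coloneqq\bigl\lceil2^{32}K(N/K)^{16/r}\bigr\rceil,\qquad B\coloneqq rD,\qquad I\coloneqq\lceil6(N/K)\log n\rceil\le n .
\]
The bound on $S$ gives
\begin{equation}\label{eq:B}
 B=O\bigl(S(n/S)^{\delta/2}\log n\bigr)\qquad\text{and}\qquad B\le n/16 .
\end{equation}
The number $U$ of positions will be chosen together with the graph.

Given a set $Y$ of items, a box is \emph{private} to $i\in Y$ if it lies in $\Gamma(i)$ and in no other $\Gamma(i')$ with $i'\in Y$. We fix sets $\Gamma(i)$ as in the next lemma, which is the usual probabilistic construction of an unbalanced expander.

\begin{lemma}\label{lem:expander}
There are sets $\Gamma(1),\dots,\Gamma(N)$ of $r$ boxes each such that
\begin{enumerate}[label=(\alph*),nosep,topsep=3pt]
\item every box lies in at most $I$ of the sets, and
\item in every set $Y$ of $K$ items, at least $3K/4$ items have at least $r/2$ private boxes.
\end{enumerate}
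\end{lemma}
\begin{proof}
Split the boxes into $r$ groups of size $D$, and let each item choose one box from each group, uniformly and independently. The number of items that choose a given box has mean $N/D\le I/6$. By a Chernoff bound, it exceeds $I$ with probability at most $2^{-I}\le n^{-6}$. So (a) fails with probability at most $n^{-5}$.

Fix $Y$ and expose its $rK$ choices one at a time. Call a choice a \emph{repeat} if its box was chosen before. Given the earlier choices, this has probability at most $K/D$. Hence there are at least $rK/16$ repeats with probability at most
\[
 2^{rK}(K/D)^{rK/16}\le2^{-rK}(K/N)^K .
\]
There are at most $(eN/K)^K$ sets $Y$, so except with probability $(e2^{-r})^K<1/2$, each has fewer than $rK/16$ repeats. A box chosen $k\ge2$ times accounts for at least $k/2$ repeats. Thus fewer than $rK/8$ choices are not private, and fewer than $K/4$ items make more than $r/2$ such choices.
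\end{proof}

\subsection{Reduction from Hidden Averages}\label{sec:reduction}

The graph has two parts: a \emph{frame}, which holds the boxes, and the \emph{wires}, which compute the averages. The frame $F$ depends on $(p,z)$. Its vertex set is fixed and contains $s$, $t$, and a \emph{hub} $u_j$ for each box $j$. Let $a_j\coloneqq s$ if $z_j=1$, and $a_j\coloneqq t$ otherwise. For a number $\gamma>0$, we require the following.
\begin{enumerate}[label=(F\arabic*),itemsep=2pt,topsep=3pt]
\item The answer to each probe is determined by a single query $P(j,p)$, where $(j,p)$ depends only on the probe.
\item Every vertex of $F$ is connected to $s$ or to $t$. Some $\{0,1\}$-valued function $f$ with $f(s)=1$ and $f(t)=0$ has $\En_F(f)\le\gamma$.
\item Every function $f$ satisfies $I\gamma\sum_j(f(u_j)-f(a_j))^2\le\eps^2\,\En_F(f)$.
\end{enumerate}
We obtain $G$ from $F$ by adding a \emph{center} $c_i$ for each item, a wire from $c_i$ to $u_j$ for each $j\in\Gamma(i)$, and a wire from $s$ to $t$. A wire is a path of total resistance $1/\gamma$ whose inner vertices, if any, are new. If its ends have the values $\alpha$ and $\beta$, its energy is at least $\gamma(\alpha-\beta)^2$, with equality for the linear interpolation. The graph $G$ is connected, and the wires do not depend on $(p,z)$. The right-hand side is $b\coloneqq e_s-e_t$.

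In both constructions below, let $k\coloneqq\lfloor n/(8B)\rfloor$, which is at least $2$ by~\eqref{eq:B}.

\subsubsection{The Weighted Frame}

Let $d\coloneqq\lceil m/(16n)\rceil$ and $U\coloneqq kd$. Call an edge \emph{heavy} if it has weight $n^5$. Attach $k$ new vertices to each hub by heavy edges, and attach $d$ new vertices to each of $s$ and $t$ by heavy edges. We call these new vertices the \emph{ports} of the vertex they are attached to. Join every port of a hub to every port of $s$ and of $t$. These edges have weight $1$, with one exception per box: reading $p_j$ as a pair $(\alpha,\beta)\in[k]\times[d]$, the edge between port $\alpha$ of $u_j$ and port $\beta$ of $a_j$ is heavy. A wire is a single edge of weight $\gamma\coloneqq n^2$.

Only the weights depend on $(p,z)$, and each is determined by one query, so (F1) holds. For (F2), give the value $1$ to $s$, the value $0$ to $t$, the value $z_j$ to $u_j$, and to each port the value of its owner. Only edges of weight $1$ contribute energy, and there are at most $n^2$ of them. For (F3), three heavy edges form a path from $u_j$ to $a_j$. So $(f(u_j)-f(a_j))^2\le3n^{-5}\En_F(f)$ for each $j$, and $I\gamma B\cdot3n^{-5}\le3/n\le\eps^2$.

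The graph has $2+B+Bk+2d+N\le n$ vertices and $Bk+2d+2Bkd+Nr+1\le m$ edges. By~\eqref{eq:B},
\begin{equation}\label{eq:Uw}
 U=\Omega(m/B)=\tOm\bigl((m/S)(n/S)^{-\delta/2}\bigr).
\end{equation}

\subsubsection{The Unweighted Frame}

Here we hide the attachment by an edge swap that leaves all degrees and list positions unchanged, as in the adjacency-list lower bound of Aryanfard et al.~\cite{AHKNV26}.

Let $U\coloneqq\min\{\binom k2,\lfloor m/(8B)\rfloor\}$, and fix a simple graph $Q$ with $k$ vertices and $U$ numbered edges. For each box $j$, take three copies $Q_j,Q_j^1,Q_j^0$ of $Q$. Join all vertices of $Q_j$ to $u_j$, all vertices of $Q_j^1$ to $s$, and all vertices of $Q_j^0$ to $t$. Let $\{v,w\}$ be edge number $p_j$ of $Q_j$, and let $\{v',w'\}$ be its copy in $Q_j^{z_j}$. Replace these two edges by $\{v,w'\}$ and $\{w,v'\}$, overwriting the four affected list entries in place. A wire is a path with $\ell\coloneqq\lceil3I/\eps^2\rceil$ edges, so $\gamma=1/\ell$.

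A probe either has a fixed answer or concerns the copies of one edge $p$ of $Q$ in one box $j$, and then $P(j,p)$ answers it. This gives (F1). The frame has exactly two components, one containing $s$ and one containing $t$, which gives (F2). For (F3), the paths $u_j,v,w',a_j$ are edge-disjoint for different $j$. Hence $\sum_j(f(u_j)-f(a_j))^2\le3\En_F(f)$, and $3I\gamma\le\eps^2$.

As $\ell=O((N/S)\log^2n)$, the wires have $(Nr+1)\ell=O(N^2\log^3n/S)=o(n)$ edges. So the graph is simple and has $B+3Bk+o(n)\le n$ vertices and $3BU+3Bk+o(n)\le m$ edges. If $m\le n^2/S$, then~\eqref{eq:B} gives
\begin{equation}\label{eq:Uu}
 U=\Omega\bigl(\min\{n^2/B^2,\,m/B\}\bigr)=\tOm\bigl((m/S)(n/S)^{-\delta}\bigr).
\end{equation}

\subsubsection{Approximate Solutions Reveal the Averages}

Let $R\coloneqq R_G(s,t)$. Given a vector $\tilde x$, we call item $i$ \emph{precise} if
\[
 \Bigl|\frac{\tilde x(c_i)-\tilde x(t)}{R}-y_i\Bigr|\le\frac\eta4 .
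\]

\begin{lemma}\label{lem:precise}
We have $\gamma\le1/R\le2Nr\gamma$. If $\|\tilde x-L^+b\|_L\le\eps\|L^+b\|_L$, then at least $3N/4$ items are precise.
\end{lemma}
\begin{proof}
Let $x\coloneqq L^+b$ and $\varphi\coloneqq(x-x(t))/R$. By Fact~\ref{fact:resistance}(a), $\En_G(\varphi)=1/R$, and $\varphi$ has minimum energy among the functions with value $1$ at $s$ and $0$ at $t$. The wire from $s$ to $t$ shows $\En_G(\varphi)\ge\gamma$. Extending the function of (F2) by $0$ at the centers and linearly along the wires shows $\En_G(\varphi)\le(Nr+2)\gamma\le2Nr\gamma$.

By (F3) and Lemma~\ref{lem:expander}(a), every $f$ with $\En_G(f)\le2Nr\gamma$ satisfies
\begin{equation}\label{eq:hubs}
 \sum_{i}\sum_{j\in\Gamma(i)}(f(u_j)-f(a_j))^2\le I\sum_j(f(u_j)-f(a_j))^2\le2\eps^2Nr .
\end{equation}
The function $\varphi$ is harmonic outside $\{s,t\}$, and all wires have the same resistance. Hence $\varphi(c_i)$ is the average of $\varphi(u_j)$ over $j\in\Gamma(i)$. Since $\varphi(a_j)=z_j$, convexity and~\eqref{eq:hubs} give
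\begin{equation}\label{eq:exact}
 \sum_i(\varphi(c_i)-y_i)^2\le2\eps^2N .
\end{equation}

Now consider the error $\Delta\coloneqq(\tilde x-\tilde x(t))/R-\varphi$. Energy is invariant under adding constants, so $\En_G(\Delta)\le\eps^2/R\le2\eps^2Nr\gamma$. Moreover, $\Delta(t)=0$, and $\Delta(s)^2\le\eps^2$ by Fact~\ref{fact:resistance}(a). For $j\in\Gamma(i)$ we have
\[
 \Delta(c_i)^2\le3\bigl[(\Delta(c_i)-\Delta(u_j))^2+(\Delta(u_j)-\Delta(a_j))^2+\Delta(a_j)^2\bigr].
\]
Sum this over all $Nr$ pairs $(i,j)$. The first terms belong to different wires and add up to at most $\En_G(\Delta)/\gamma\le2\eps^2Nr$. The second terms add up to at most $2\eps^2Nr$ by~\eqref{eq:hubs}, and the third terms to at most $\eps^2Nr$. Thus $\sum_i\Delta(c_i)^2\le15\eps^2N$. Together with~\eqref{eq:exact}, this yields
\[
 \sum_i\Bigl(\frac{\tilde x(c_i)-\tilde x(t)}{R}-y_i\Bigr)^2\le(\sqrt{15}+\sqrt2)^2\eps^2N\le32\eps^2N .
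\]
So at most $32\eps^2N\cdot16/\eta^2=2^{29}r\eps^2N\le N/4$ items are not precise.
\end{proof}

\subsection{Block Lower Bound}\label{sec:block}

In this subsection, the algorithms have unlimited space and start with no information about $(p,z)$. We begin with guesses that are made without any query.

\begin{lemma}\label{lem:guess}
Every fixed guess is good for at most a $2^{-K}$ fraction of the vectors $z\in\{0,1\}^B$.
\end{lemma}
\begin{proof}
Let $Y'\subseteq Y$ consist of the items with at least $r/2$ private boxes, and condition on all bits that are not private to an item of $Y'$. The values $y_i$ with $i\in Y'$ are then independent. The event $|\hat y_i-y_i|\le\eta$ confines a sum of at least $r/2$ fair bits to at most $2\eta r+1$ integers, each of which has probability at most $\sqrt{2/r}$. So its probability is at most $\sqrt2\,(2^{-9}+r^{-1/2})\le2^{-8}$. By Lemma~\ref{lem:expander}(b), a good guess needs this event for at least $K/4$ items of $Y'$. This has probability at most $2^K\cdot2^{-8K/4}=2^{-K}$.
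\end{proof}

\subsubsection{Classical Algorithms}

\begin{lemma}\label{lem:classical}
A randomized algorithm with at most $q\coloneqq\lfloor hU/6\rfloor$ queries outputs a good guess with probability at most $2^{1-h}$.
\end{lemma}
\begin{proof}
By averaging, we may assume that the algorithm is deterministic. We first bound the number of opened boxes, adapting the count of successful probes in~\cite{AHKNV26}. Fix $z$ and a set $W\subseteq[q]$ of size $h$, and suppose that the first $h$ distinct boxes are opened at exactly the times in $W$. This determines the run up to time $\max W$. Indeed, a query at a time in $W$ returns the bit of its box, so does a repetition of such a query, and every other query returns $\bot$. In particular, it prescribes $p_j$ for $h$ distinct boxes, which has probability $U^{-h}$. So $h$ or more boxes are opened with probability at most
\[
 \binom qhU^{-h}\le\Bigl(\frac{eq}{hU}\Bigr)^h\le2^{-h}.
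\]
Now condition on a complete run that opens fewer than $h$ boxes. The run determines the guess, and the bits of the unopened boxes remain uniform and independent. By Lemma~\ref{lem:guess}, the guess is good with conditional probability at most $2^h\cdot2^{-K}\le2^{-h}$.
\end{proof}

\subsubsection{Quantum Algorithms}

A quantum query XORs an encoding of $P(j,p)$ into an answer register. We encode $\bot$ by the zero string.

\begin{lemma}\label{lem:quantum}
A quantum algorithm with at most $q\coloneqq\lfloor h\sqrt U/12\rfloor$ queries outputs a good guess with probability at most $2^{1-h}$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is unitary, makes exactly $q$ queries, and reads its guess from a final measurement in the standard basis. We keep each pair $(p_j,z_j)$ in an additional register, which starts in the uniform superposition $\phi$ over $[U]\times\{0,1\}$. A query becomes a unitary $O$ that is controlled by these registers. Let $\psi_i$ be the joint state after $i$ queries and the operations that follow them. The success probability is $\|\Pi_{\rm good}\psi_q\|^2$, where $\Pi_{\rm good}$ projects onto the basis states whose guess is good for their $z$.

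Decompose the space of each box into the span of $\phi$ and its orthogonal complement. Let $\Pi_w$ project onto the part in which exactly $w$ boxes lie in the complement, and define $\Pi_{\ge w}$ and $\Pi_{<w}$ as the corresponding sums. The algorithm's own operations commute with these projections.

\emph{Few boxes leave $\phi$.} The unitary $O$ is block diagonal with respect to the queried pair $(j,p)$. For a given pair, it acts on no box other than $j$. So it raises $w$ by at most one, and only on the component in which box $j$ is in state $\phi$. It also acts as the identity unless $p_j=p$, and the part of $\phi$ with $p_j=p$ has norm $U^{-1/2}$. Hence $\|\Pi_wO\,\Pi_{w-1}\|=\|\Pi_w(O-\mathrm{Id})\Pi_{w-1}\|\le2/\sqrt U$, and
\[
 \|\Pi_{\ge w}\psi_{i+1}\|\le\|\Pi_{\ge w}\psi_i\|+\frac2{\sqrt U}\,\|\Pi_{\ge w-1}\psi_i\| .
\]
As $\Pi_{\ge1}\psi_0=0$, induction gives $\|\Pi_{\ge h}\psi_q\|\le\binom qh(2/\sqrt U)^h\le(2e/12)^h\le2^{-h}$.

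\emph{The rest has low degree.} Fix the positions $p$ and a basis state of the algorithm, and let $\mathcal Z$ be the set of all $z$ for which the guess of this basis state is good. Let $f(z)$ be the real or the imaginary part of the corresponding amplitude of $\Pi_{<h}\psi_q$. The amplitudes of $\phi$ are all equal, so $f$ is a sum of functions that each depend on fewer than $h$ bits. Thus $f$ has degree less than $h$. The Cauchy--Schwarz inequality, Fact~\ref{fact:tools}(a), and Lemma~\ref{lem:guess} give
\[
 \Ex[f^2\mathbf 1_{\mathcal Z}]\le\sqrt{\Ex[f^4]\Pr[z\in\mathcal Z]}\le3^h\,2^{-K/2}\,\Ex[f^2]\le4^{-h}\,\Ex[f^2].
\]
Summing over both parts, all $p$, and all basis states, we get $\|\Pi_{\rm good}\Pi_{<h}\psi_q\|\le2^{-h}$. So the success probability is at most $(2\cdot2^{-h})^2\le2^{1-h}$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:classical} and~\ref{thm:quantum}}\label{sec:final}

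\begin{proposition}\label{prop:main}
For either frame, an $\eps$-solver with space $S$ for the graphs $G$ makes $\Omega(NU)$ probes if it is classical, and $\Omega(N\sqrt U)$ probes if it is quantum. With unlimited space, it makes $\Omega(SU)$ and $\Omega(S\sqrt U)$ probes, respectively.
\end{proposition}
\begin{proof}
Let $q$ be as in Lemma~\ref{lem:classical} or Lemma~\ref{lem:quantum}, and cut the solver into \emph{blocks} of $\lfloor q/2\rfloor$ probes. By (F1), two queries simulate a probe, where the second one uncomputes the answer of the first. So $q$ queries simulate a block. We claim that there are more than $N/(4K)$ blocks, which proves the first statement, as $K=8h$. Suppose otherwise.

\emph{Some block prints many precise items.} Consider a run in which the solver succeeds. Within each block, divide the outputs for centers into consecutive \emph{batches} of $K$, leaving fewer than $K$ over. At most $N/4$ centers are left over in total. By Lemma~\ref{lem:precise}, the batches contain at least $N/2$ precise items. As there are at most $N/K$ batches, one of them contains at least $K/2$ precise items.

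\emph{Such a batch yields a good guess.} The block need not know $R$ or $\tilde x(t)$, so we also guess a scale and a shift. Fix a set $\mathcal R$ of $O(\eta^{-1}\log n)\le n$ numbers such that each $R$ in the range of Lemma~\ref{lem:precise} has an $R'\in\mathcal R$ with $|R/R'-1|\le\eta/4$. A \emph{hint} consists of the index of a block, the index of a batch in this block, a place in this batch, a number $y^*\in\{0,1/r,\dots,1\}$, and a number $R'\in\mathcal R$. There are at most $n^5$ hints. If $i^*$ is the item at the given place, the hint turns the batch into the guess
\[
 \hat y_i\coloneqq y^*+\frac{\tilde x(c_i)-\tilde x(c_{i^*})}{R'} .
\]
If the batch does not exist or repeats an item, we take an arbitrary fixed guess. In either case, the guess depends only on the hint and on the outputs of one block.

In a successful run, take the batch found above, a precise item $i^*$ in it, $y^*\coloneqq y_{i^*}$, and $R'$ with $|R/R'-1|\le\eta/4$. For a precise item $i$, the number $(\tilde x(c_i)-\tilde x(c_{i^*}))/R$ is within $\eta/2$ of $y_i-y_{i^*}$. Its absolute value is at most $2$, so replacing $R$ by $R'$ changes it by at most $\eta/2$. Hence $|\hat y_i-y_i|\le\eta$, and the guess is good. Thus, for every $(p,z)$, a uniformly random hint produces a good guess with probability at least $\frac23n^{-5}$.

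\emph{Removing the memory.} Consider the algorithm that draws a random hint and runs only the block that it names, starting from a uniformly random state, or from the maximally mixed state in the quantum case. Every distribution on $S$ bits is at most $2^S$ times the uniform one. Likewise, every density matrix on $S$ qubits is at most $2^S$ times the maximally mixed one in the semidefinite order~\cite{Aar05,KSW07}. So this algorithm makes at most $q$ queries and outputs a good guess with probability at least
\[
 \tfrac23\,n^{-5}\,2^{-S}\ge\tfrac23\,2^{-6S}>2^{1-h}.
\]
This contradicts Lemma~\ref{lem:classical} or Lemma~\ref{lem:quantum}.

For the second statement, suppose that the solver has only one block. Its initial state does not depend on the input, so we reach the same contradiction without the factor $2^{-S}$, whatever its space. Hence it makes more than $\lfloor q/2\rfloor$ probes.
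\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:classical} and~\ref{thm:quantum}]
First let $S\le n/\log^5n$. For the weighted frame, $N=\tOm(n)$, and~\eqref{eq:Uw} gives
\[
 NU=\tOm\bigl(m(n/S)^{1-\delta}\bigr),\qquad N\sqrt U=\tOm\bigl(\sqrt{mn}\,(n/S)^{1/2-\delta}\bigr).
\]
For the unweighted frame, $N=\tOm(\sqrt{nS})$, and~\eqref{eq:Uu} gives $NU=\tOm(m(n/S)^{1/2-\delta})$. The theorems follow from the first statement of Proposition~\ref{prop:main}.

For larger $S$, the claimed bounds are $\tOm(m)$ and $\tOm(\sqrt{mn})$. They follow from the second statement of Proposition~\ref{prop:main}, applied to the graphs built for the parameter $\lfloor n/\log^5n\rfloor$. This also covers solvers with more than $n$ bits, as needed for Corollary~\ref{cor:product}.
\end{proof}

\begin{remark}
The weighted frame hides a heavy edge in an unsorted list. For $m\le n^2/S$, this feature is not needed. Take the unweighted frame, give all its edges weight $n^2$, let each wire be one edge of weight $1$, and use $N=\lfloor n/(8r)\rfloor$. Then (F1)--(F3) hold with $\gamma=1$, and the weight at each list position is independent of $(p,z)$. By~\eqref{eq:Uu}, Theorem~\ref{thm:classical}(a) therefore holds in this range even if the lists are sorted by weight and come with prefix sums.
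\end{remark}

\section{Upper Bounds for Unweighted Graphs}\label{sec:upper}

In this section, $G$ is a connected simple unweighted graph.

\subsection{Proof of Theorem~\ref{thm:solver}}

We store a set $A$ of \emph{landmarks}, which contains vertex $1$ and each other vertex independently with probability $S/n$. We use the notation $\tau,\tau^+,H,M$ of Section~\ref{sec:prelims}. The following lemma averages over the landmarks and the trajectory, as in~\cite{AHKNV26}.

\begin{lemma}\label{lem:landmarks}
There is $t_0=\tO((n/S)^3)$ such that, with probability at least $0.98$ over $A$, we have $|A|\le200S$ and $\Pr_v[\tau>jt_0]\le2^{-j}$ for all vertices $v$ and integers $j\ge0$. In particular, $\Ex_v[\tau]\le2t_0$.
\end{lemma}
\begin{proof}
By Markov's inequality, the bound on $|A|$ fails with probability at most $0.01$. Let $k\coloneqq\min\{n,\lceil(n/S)\ln(400n)\rceil\}$. By Fact~\ref{fact:tools}(b), there is $t_0=O(k^3)$ such that a walk of $t_0$ steps from any vertex visits at least $k$ distinct vertices with probability at least $3/4$. Let $\pi_v$ be the probability, given $A$, that the walk from $v$ does so and still misses $A$. A fixed set of $k$ vertices misses $A$ with probability at most $1/(400n)$, so $\Ex[\pi_v]\le1/(400n)$. By Markov's inequality and a union bound, all $\pi_v$ are at most $1/4$, except with probability $0.01$. Then $\Pr_v[\tau>t_0]\le1/2$ for all $v$, and the Markov property gives the claim.
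\end{proof}

Let $\ell\coloneqq1+5t_0\lceil\log n\rceil$ and $J\coloneqq\lceil C\ell\log n/\eps^2\rceil$ for a large constant $C$. The algorithm has four steps. All its walks are independent and run one at a time.
\begin{description}[itemsep=2pt]
\item[Step 1.] From each landmark $a$, run $Jd(a)$ walks until time $\tau^+$, and discard a walk once it exceeds $\ell$ steps. A walk that ends at $a'$ produces an edge $aa'$ of weight $1/(2J)$. Stream these edges into the sparsifier of Fact~\ref{fact:tools}(d), and call its result $\widetilde M$.
\item[Step 2.] Start with $\tilde c=0\in\mathbb R^A$. From each vertex $v$, run $Jd(v)$ walks until time $\tau$. Each adds $b(v)/(Jd(v))$ to $\tilde c(X_\tau)$.
\item[Step 3.] Compute a solution $\tilde y$ of $\widetilde M\tilde y=\tilde c$ with accuracy $\eps$.
\item[Step 4.] From each vertex $v$, run $J$ walks until time $\tau$. Output as $\tilde x(v)$ the average over these walks of
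\[
 Z\coloneqq\tilde y(X_\tau)+\sum_{i<\tau}b(X_i)/d(X_i).
\]
\end{description}

\subsubsection*{Correctness Analysis}

Fix landmarks as in Lemma~\ref{lem:landmarks}. Let $x\coloneqq L^+b$, $y\coloneqq x|_A$, and $c\coloneqq H^\top b$. By Fact~\ref{fact:schur}, $My=c$ and $\|y\|_M\le\|x\|_L$. We show that the error is $O(\eps)\|x\|_L$ with probability at least $0.9$, which suffices after dividing $\eps$ by a constant.

\emph{Step 1.} Let $\widehat M$ be the Laplacian of the streamed edges. If no walk were discarded, its expectation would be $M$, by Fact~\ref{fact:schur}. An edge $aa'$ of weight $w$ has a Laplacian that is $\preceq wR(a,a')M$, by Facts~\ref{fact:resistance}(a) and~\ref{fact:schur}. A walk is discarded with probability at most $n^{-5}$, so the expected discarded weight is at most $mn^{-5}$. All resistances are at most $n$, and hence $(1-n^{-2})M\preceq\Ex\widehat M\preceq M$. A walk that is kept has $R(a,a')\le\ell$, so it contributes a matrix that is $\preceq(\ell/J)\,\Ex\widehat M$. By Fact~\ref{fact:tools}(c) and~(d), $\widetilde M$ is within a factor $1\pm O(\eps)$ of $M$ with probability at least $0.99$.

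\emph{Steps 2 and 3.} The vector $\tilde c$ sums to zero and has expectation $c$. In the seminorm of $L^+$, the variance of $e_{X_\tau}$ for a walk from $v$ is at most $\Ex_v[R(v,X_\tau)]\le2t_0$. Moreover, $b(v)^2\le d(v)\sum_{w\sim v}(x(v)-x(w))^2$, since $b=Lx$. By independence and Fact~\ref{fact:schur},
\[
 \Ex\|\tilde c-c\|_{M^+}^2\le\frac{2t_0}J\sum_v\frac{b(v)^2}{d(v)}\le\frac{4t_0}J\,\En(x).
\]
So $\|M^+\tilde c-y\|_M=\|\tilde c-c\|_{M^+}\le\eps\|x\|_L$ with probability at least $0.99$. Replacing $M$ by $\widetilde M$, and solving approximately, each change the solution by $O(\eps)\|M^+\tilde c\|_M$. Thus $\|\tilde y-y\|_M=O(\eps)\|x\|_L$.

\emph{Step 4.} Condition on $\tilde y$, and let $u\coloneqq x+H(\tilde y-y)$. Then $\|u-x\|_L=\|\tilde y-y\|_M$. Also, $u=\tilde y$ on $A$, and $Lu=b$ outside $A$. Hence $u(X_j)+\sum_{i<j}b(X_i)/d(X_i)$ is a martingale up to time $\tau$, and its final value is $Z$. So $\Ex_v[Z]=u(v)$. A step from a vertex $w$ has conditional variance at most $\sigma(w)\coloneqq\frac1{d(w)}\sum_{w'\sim w}(u(w')-u(w))^2$. Let $g(v,w)$ be the expected number of visits to $w$ before time $\tau$ for the walk from $v$. Reversibility gives $d(v)g(v,w)=d(w)g(w,v)$, and therefore
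\[
 \sum_vd(v)\Var_v(Z)\le\sum_{v,w}d(v)g(v,w)\sigma(w)=\sum_wd(w)\sigma(w)\,\Ex_w[\tau]\le4t_0\,\En(u).
\]
The errors $\tilde x(v)-u(v)$ are independent and have mean zero. So $\Ex[\En(\tilde x-u)]=\sum_vd(v)\Var_v(Z)/J\le4t_0\En(u)/J$. By Markov's inequality, $\|\tilde x-u\|_L\le\eps\|u\|_L$ with probability at least $0.99$, and then $\|\tilde x-x\|_L=O(\eps)\|x\|_L$. Rounding to polylogarithmically many bits does not affect these bounds, as $\En(x)\ge1/(2n)$ for every nonzero integer vector $b$.

\subsubsection*{Time and Space Analysis}

We store $A$ in a search tree, together with the sparsifier, two vectors on $A$, and the current walk. This takes space $\tO(S/\eps^2)$. There are $O(mJ)$ walks of expected length $O(t_0)$, so the expected time is $\tO(mJt_0)=\tO(m(n/S)^6/\eps^2)$. We abort if $|A|>200S$ or if the time exceeds $100$ times this bound. The total failure probability stays below $1/3$. \qed

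\subsection{Proof of Theorem~\ref{thm:resistance}}

Write $R\coloneqq R_G(s,t)$, and $d_e\coloneqq\max\{d(u),d(v)\}$ for an edge $e=uv$. For $\lambda\ge1$, let $\mu_\lambda$ be the effective resistance between $s$ and $t$ when each edge $e$ has resistance $\lambda+d_e$. Set $\theta\coloneqq16n/\eps$, $J\coloneqq\lceil\log(8\theta n)\rceil$, and $k\coloneqq\lceil160J/\eps^2\rceil$. The algorithm consists of two functions.
\begin{description}[itemsep=2pt]
\item[\texttt{Trial}$(\lambda)$:] walks from $s$ until it hits $t$, and returns the number of time steps spent at $s$. At a vertex $u$, it draws a uniform neighbor $v$, moves there with probability $d(u)/(\lambda+d_{uv})$, and otherwise stays at $u$.
\item[\texttt{Estimate}:] for $\lambda=1,2,4,\dots,2^J$, computes the average $\hat\mu_\lambda$ of $k$ calls of \texttt{Trial}$(\lambda)$. At the first $\lambda$ with $\hat\mu_\lambda\ge\theta$, it returns $\hat\mu_\lambda/\lambda$. It aborts if there is no such $\lambda$, or after $40Jk\theta n$ steps in total.
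\end{description}
A trial crosses the edge $uv$ from $u$ with probability $1/(\lambda+d_{uv})$. It is thus the random walk for the resistances $\lambda+d_e$, with loops that bring the weight of every vertex to $1$. By Fact~\ref{fact:resistance}(c), its result is geometric with mean $\mu_\lambda$, and its expected length is at most $n\mu_\lambda$.

\subsubsection*{Correctness Analysis}

The degrees along a shortest path sum to at most $3n$, a fact that underlies the analysis of the Metropolis walk~\cite{NOSY10,Kos13}. We need a version for electrical flows.

\begin{lemma}\label{lem:degrees}
For every $\lambda\ge1$, we have $\lambda R\le\mu_\lambda\le\lambda R+4n$.
\end{lemma}
\begin{proof}
The lower bound is immediate from Fact~\ref{fact:resistance}(b). For the upper bound, let $x\coloneqq L^+(e_s-e_t)$, and let $f_{uv}\coloneqq|x(u)-x(v)|$ be the current on the edge $uv$. Using this flow in Fact~\ref{fact:resistance}(b) gives $\mu_\lambda\le\lambda R+\sum_ed_ef_e^2$. It remains to bound the last sum by $4n$.

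For a real number $a$ that is not a value of $x$, let $E_a$ be the set of edges whose two potentials lie on different sides of $a$. By the maximum principle, $E_a$ is empty or is a cut between $s$ and $t$. All current crosses this cut in the same direction, so $\sum_{e\in E_a}f_e\le1$. In particular, $f_e\le1$ for every edge $e$. If $uv\in E_a$, every neighbor of $u$ or $v$ therefore has a potential within $2$ of $a$. As $G$ is simple, $d_{uv}\le n_a\coloneqq|\{w:|x(w)-a|\le2\}|$. An edge $e$ lies in $E_a$ for a set of numbers $a$ of measure $f_e$. Hence
\[
 \sum_ed_ef_e^2=\int\sum_{e\in E_a}d_ef_e\,da\le\int n_a\,da=4n. \qedhere
\]
\end{proof}

Let $\lambda^*$ be the least power of two with $\mu_{\lambda^*}\ge2\theta$. We have $\mu_1\le5n<2\theta$ and $\mu_{2\lambda}\le2\mu_\lambda$, so $\mu_\lambda<4\theta$ for all $\lambda\le\lambda^*$. Since $\mu_\lambda\ge\lambda R\ge\lambda/n$, it follows that $\lambda^*<4\theta n$. So at most $J$ rounds have $\lambda\le\lambda^*$.

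The variance of a geometric variable is at most its squared mean. By Chebyshev's inequality and a union bound, with probability at least $0.9$, all these rounds satisfy $|\hat\mu_\lambda-\mu_\lambda|\le\eps\mu_\lambda/4$. They take at most $4Jk\theta n$ steps in expectation, so with probability at least $0.9$ they finish within the step limit. If both events hold, the algorithm returns at some $\lambda\le\lambda^*$, and this $\lambda$ has $\mu_\lambda\ge\theta/2=8n/\eps$. Lemma~\ref{lem:degrees} gives $(1-\eps/2)\mu_\lambda\le\lambda R\le\mu_\lambda$. As $\eps\le1/2$,
\[
 (1-\eps/4)R\le\frac{\hat\mu_\lambda}\lambda\le\frac{1+\eps/4}{1-\eps/2}\,R\le(1+\eps)R .
\]

\subsubsection*{Time and Space Analysis}

Each step takes constant time, and there are at most $40Jk\theta n=O(n^2\eps^{-3}\log^2(n/\eps))$ steps. The algorithm stores a constant number of vertices and counters, each of $O(\log(n/\eps))$ bits. \qed

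\begin{remark}\label{rem:entry}
For $x=L^+(e_s-e_t)$, an $\eps$-solver determines $x(v)-x(t)$ up to an error $\eps\sqrt{R_1R_2}$, where $R_1\coloneqq R(s,t)$ and $R_2\coloneqq R(v,t)$. Theorem~\ref{thm:resistance} achieves the same error in time $\tO(n^2/\eps^6)$ and logarithmic space, for $\eps\ge1/n$. Indeed, $x(v)-x(t)=(R_1+R_2-R(s,v))/2$, and this number lies in $[0,\min\{R_1,R_2\}]$. Estimate the three resistances within a factor $1\pm\eps^2/4$, evaluate the formula, and clip the result to the estimated interval. The error is at most $(\eps^2/2)\max\{R_1,R_2\}$ and at most $2\min\{R_1,R_2\}$, and hence at most their geometric mean $\eps\sqrt{R_1R_2}$.
\end{remark}

\appendix
\section{Related Work}\label{sec:related}

\paragraph{Time--space tradeoffs for linear algebra.}
The block method was introduced by Borodin and Cook~\cite{BC82} for sorting. Abrahamson~\cite{Abr91} combined it with matrix rigidity to prove $TS=\Omega(n^2)$ for matrix--vector products and $TS=\Omega(n^3)$ for general linear systems. Beame, Kornerup, and Whitmeyer~\cite{BKW24} extended these bounds to quantum algorithms. These are the closest earlier results. They count an output as correct only if it is exact, so they do not apply to a solver that must only keep the total energy of its errors below a constant fraction of the energy of the solution.

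\paragraph{Direct products of search problems.}
Klauck, \v Spalek, and de Wolf~\cite{KSW07} derived classical and quantum tradeoffs for Boolean matrix products by showing that any $\Theta(S)$ outputs solve many independent search problems. Our boxes play the same role. Their bounds assume a fixed output order, which Lemma~\ref{lem:guess} lets us avoid. The first half of the proof of Lemma~\ref{lem:quantum} is the recording technique of Zhandry~\cite{Zha19}, as applied to search by Hamoudi and Magniez~\cite{HM23}.

\paragraph{Hidden edges.}
Swapping two edges to hide a connection is a standard device in sublinear algorithms; see, for instance, Eden and Rosenbaum~\cite{ER18}. Aryanfard, Henzinger, Kuszmaul, Nogler, and Vassilevska Williams~\cite{AHKNV26} use $\Theta(S)$ such gadgets against dynamic connectivity algorithms that have workspace $S$ and can reread the graph. We take from their paper the in-place form of the gadget, the counting argument in Lemma~\ref{lem:classical}, and the averaging in Lemma~\ref{lem:landmarks}. In their setting, the updates choose which gadget is tested. A static solver chooses for itself, which is why we need the centers and wires.

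\paragraph{Other lower bounds for Laplacian systems.}
Andoni, Krauthgamer, and Pogrow~\cite{AKP19} bound the number of probes needed for one coordinate of the solution in terms of the condition number. Such bounds never exceed the size of the input. Forster et al.~\cite{FGLPSY21} prove a lower bound on the number of rounds of distributed solvers. Neither result restricts the workspace.

\paragraph{Random walks in small space.}
Landmarks were introduced by Broder, Karlin, Raghavan, and Upfal~\cite{BKRU94} for connectivity. Sampling a Schur complement by walks to random terminals, and projecting demands along these walks, appear in the dynamic algorithms of Durfee, Gao, Goranci, and Peng~\cite{DGGP19}. Theorem~\ref{thm:solver} combines these ideas with a streaming sparsifier and an analysis of the extension step. Degree-dependent walks with hitting time $O(n^2)$ were studied by Nonaka et al.~\cite{NOSY10}, by Kosowski~\cite{Kos13}, who used them to decide connectivity in time $\tO(n^2)$ and logarithmic space, and by David and Feige~\cite{DF18}. Theorem~\ref{thm:resistance} shows that the same resources suffice to approximate the resistances of the original graph.

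\end{document}
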